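# Sharp exponents for horizontal β-numbers in Heisenberg groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hahlomaa proved that a $k$-regular set in $\mathbb H^n$, $k\le n$, has big pieces of bi-Lipschitz images if the squares of its horizontal $\beta$-numbers satisfy a Carleson condition. For $k=n$ we replace the exponent $2$ by $4$ and show that the resulting condition is also necessary. For $k<n$ we obtain a characterization by adding a term that measures the distance to complex $k$-planes. All exponents are sharp. The same method proves the endpoint case of the Li–Schul traveling salesman theorem in $\mathbb H^1$.

## 1. Introduction

### Setting

Let $\mathbb H^n=\mathbb C^n\times\mathbb R$ with
$$(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big),\qquad \omega(z,z')=\operatorname{Im}\sum_j\bar z_jz_j' .$$
We use the Korányi metric $d(p,q)=\|p^{-1}q\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$. This is isometrically isomorphic to the model in [H]. Balls are closed, and $\pi(z,t)=z$.

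Fix $1\le k\le n$. A *horizontal $k$-plane* is a left translate of $V_0\times\{0\}$, where $V_0\subset\mathbb C^n$ is a real $k$-dimensional subspace on which $\omega$ vanishes.

A closed set $E\subset\mathbb H^n$ is *$k$-regular* if $\mu=\mathcal H^k|_E$ satisfies $\mu(B(x,r))\approx r^k$ for $x\in E$ and $0<r\le\operatorname{diam}E$. It has *big pieces of bi-Lipschitz images* (BPBI) if there are $L,c>0$ such that, for all $x\in E$ and $0<r<\operatorname{diam}E$, some $L$-bi-Lipschitz map $f:A\to E$ with $A\subset B^k(0,r)\subset\mathbb R^k$ satisfies $\mu(f(A)\cap B(x,r))\ge cr^k$. By [S], replacing "bi-Lipschitz" by "Lipschitz" gives the same class.

Write $\|g\|_q=(r^{-k}\int_{B(x,r)}|g|^q\,d\mu)^{1/q}$, with the supremum over $E\cap B(x,r)$ if $q=\infty$. Define
$$\beta_q(x,r)=\inf_V\Big\|\frac{d(\cdot,V)}r\Big\|_q,\qquad \beta=\beta_1,$$
$$\beta_\pi(x,r)=\inf_U\Big\|\frac{\operatorname{dist}(\pi(\cdot),U)}r\Big\|_1,\qquad \beta_{\mathbb C}(x,r)=\inf_W\Big\|\frac{\operatorname{dist}(\pi(\cdot),W)}r\Big\|_1,$$
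$$\hat\beta(x,r)^4=\inf_V\Big(\Big\|\frac{\operatorname{dist}(\pi(\cdot),\pi V)}r\Big\|_1^2+\Big\|\frac{d(\cdot,V)}r\Big\|_1^4\Big).$$
Here $V$ ranges over horizontal $k$-planes, $U$ over real affine $k$-planes in $\mathbb C^n$, and $W$ over complex affine subspaces of complex dimension $k$. The number $\hat\beta$ is an $L^1$ version of Li's stratified $\beta$-number [Li]. Every $U$ lies in some $W$, so
$$\beta_{\mathbb C}\le\beta_\pi\le\beta\lesssim1,\qquad \beta^4+\beta_{\mathbb C}^2\le\hat\beta^4\lesssim\beta^2. \tag{1.1}$$
If $k=n$, then $\beta_{\mathbb C}\equiv0$.

A function $h\ge0$ on $E\times(0,\infty)$ is *Carleson* if
$$\int_0^R\int_{B(x,R)}h(y,r)\,d\mu(y)\frac{dr}r\le CR^k\qquad(x\in E,\ R>0).$$
The *weak geometric lemma* (WGL) says that $\mathbf 1_{\{\beta_\infty>\varepsilon\}}$ is Carleson for each $\varepsilon>0$.

### Previous results

Hahlomaa [H], following David and Semmes [DS1], proved that $E$ has BPBI if $\beta^2$ is Carleson. Fässler, Pinamonti and Zambanini improved this as follows.

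**Theorem FPZ** ([FPZ, Theorem 1.1] and the sentence following it). *If $E$ is $k$-regular, $\beta_\pi^2$ is Carleson and the WGL holds, then $E$ has BPBI.*

They deduced that it suffices for $\hat\beta^4$ to be Carleson. They also showed that the hypotheses of Theorem FPZ give a corona decomposition by intrinsic Lipschitz graphs, and that such a decomposition implies BPBI [FPZ, Corollaries 1.3, 1.7, 1.8].

Chen, Fässler and Zambanini [CFZ] proved that this corona decomposition is equivalent to the hypotheses of Theorem FPZ, with an $L^2$-based $\beta_\pi$. They also proved that $\beta_2^p$ is Carleson on intrinsic Lipschitz graphs. They obtain $p=4$ for $k\in\{1,n\}$, and for $1<k<n$ exponents that they describe as likely not sharp.

For arbitrary sets in $\mathbb H^1$, Li and Schul [LS1, LS2], improving on [FFP], showed that summability of $\beta_\infty^4$ is necessary for lying on a rectifiable curve, and that summability of $\beta_\infty^p$ for some $p<4$ is sufficient. Sufficiency at $p=4$ is stated as unknown in [Li, after Theorem 1.2].

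### New results

**Theorem A.** *Let $1\le k\le n$ and let $E\subset\mathbb H^n$ be $k$-regular. The following are equivalent.*

1. *$E$ has BPBI.*
2. *$\hat\beta^4$ is Carleson.*
3. *$\beta^4+\beta_{\mathbb C}^2$ is Carleson.*
4. *$\beta_\pi^2$ is Carleson and the WGL holds.*

*These conditions imply that $\beta_q^4$ is Carleson for every $q\in[1,\infty]$ with $1/q>1/4-1/k$.*

*In particular, an $n$-regular set in $\mathbb H^n$ has BPBI if and only if*
$$\int_0^R\int_{B(x,R)}\beta_1(y,r)^4\,d\mu(y)\frac{dr}r\le CR^n\qquad(x\in E,\ R>0).$$

The implication (2)⇒(3) follows from (1.1), and (4)⇒(1) is Theorem FPZ. We prove (3)⇒(4) and (1)⇒(2).

The first of these weakens Hahlomaa's hypothesis, and the stratified hypothesis of [FPZ], for every $k$. The second gives the converse of Theorem FPZ, so BPBI is equivalent to having a corona decomposition by intrinsic Lipschitz graphs. Entire intrinsic Lipschitz graphs are bi-Lipschitz images of $\mathbb R^k$, so Theorem A also gives $p=4$ in [CFZ, Theorem 1.2] in all dimensions.

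**Theorem B.** *Let $p>0$, and consider all $k$-regular sets in $\mathbb H^n$.*

* *(a) The condition "$\beta^p$ is Carleson" implies BPBI exactly when $p\le4$ if $k=n$, and exactly when $p\le2$ if $k<n$.*
* *(b) BPBI implies that $\beta^p$ is Carleson exactly when $p\ge4$.*
* *(c) In Theorem A(3) the exponent $4$ cannot be increased. If $k<n$, neither can the exponent $2$.*

For $k=1$, the failure of necessity for $p<4$ is known [J, Li, FPZ].

For an arbitrary $E\subset\mathbb H^1$ and $p\in\mathbb H^1$, define $\beta_\infty^E(p,r)$ as above using horizontal lines, with value $0$ if $E\cap B(p,r)=\emptyset$. Let $\ell(E)$ be the infimum of $\mathcal H^1(\Gamma)$ over rectifiable curves $\Gamma\supset E$. Let $dp$ denote Haar measure.

**Theorem C.** *For every $E\subset\mathbb H^1$, with absolute constants,*
$$\ell(E)\approx\operatorname{diam}E+\int_0^\infty\int_{\mathbb H^1}\beta^E_\infty(p,r)^4\,dp\,\frac{dr}{r^4}.$$

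The main new ingredient is Lemma 3.1. If two horizontal planes are $\varepsilon$-close to a set that is not concentrated near a quadric, then they differ by only $O(\varepsilon^2)$ in the symplectically conjugate directions.

### Quoted tools

Besides Theorem FPZ and Christ's dyadic cubes [C], we use three results.

* **Wenger–Young [WY].** If $k\le n$, every $L$-Lipschitz map from a subset of $\mathbb R^k$ to $\mathbb H^n$ has a $C(n)L$-Lipschitz extension to $\mathbb R^k$.

* **Dorronsoro [D].** For Lipschitz $F:\mathbb R^k\to\mathbb R^N$, put
$$\Omega(u,\rho)^2=\inf_{A\text{ affine}}\rho^{-k-2}\int_{B^k(u,\rho)}|F-A|^2.$$
Then $\int_0^R\int_{B^k(u_0,R)}\Omega(u,\rho)^2\,du\,\frac{d\rho}\rho\lesssim\operatorname{Lip}(F)^2R^k$.

* **Li [Li, Theorem 1.5].** For $E\subset\mathbb H^1$, put
$$\hat\beta^E_\infty(p,r)^4=\inf_V\Big(\sup_{y\in E\cap B(p,r)}\frac{\operatorname{dist}(\pi y,\pi V)^2}{r^2}+\sup_{y\in E\cap B(p,r)}\frac{d(y,V)^4}{r^4}\Big).$$
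Then $\ell(E)\approx\operatorname{diam}E+\iint\hat\beta^E_\infty(p,r)^4\,dp\,dr/r^4$.

## 2. Preliminaries

Implicit constants may depend on $n$, on the regularity constant, and on constants in the hypotheses.

Left translations and unitary maps of $\mathbb C^n$ are isometries. Together they act transitively on horizontal $k$-planes. These maps and the dilations $(z,t)\mapsto(\lambda z,\lambda^2t)$ preserve all our coefficients.

Write points as $p=(a+ib,w,t)$, with $a,b\in\mathbb R^k$ and $w\in\mathbb C^{n-k}$. Put
$$\zeta=t-\tfrac12a\cdot b,\qquad V_*=\{(s,0,0):s\in\mathbb R^k\}.$$
Since $(s,0,0)^{-1}p=(a-s+ib,\,w,\,\zeta+\frac12(a-s)\cdot b)$, we have
$$d(p,V_*)\approx d\big(p,(a,0,0)\big)\approx|b|+|w|+|\zeta|^{1/2}. \tag{2.1}$$

Let $f=(F,t)$ be a Lipschitz map from $\mathbb R^k$, or from an interval, to $\mathbb H^n$. Then $t(u')-t(u)-\frac12\omega(F(u),F(u'))=O(|u-u'|^2)$. Hence $t$ is locally Lipschitz, and almost everywhere the coordinates of $f$ satisfy
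$$\partial_jt=\tfrac12\omega(F,\partial_jF),\qquad\text{equivalently}\qquad \partial_j\zeta=-b\cdot\partial_ja+\tfrac12\omega(w,\partial_jw). \tag{2.2}$$

We use three elementary facts about the coefficients.

* Each coefficient $h$ is bounded and *quasi-monotone*: $h(x,r)\lesssim h(x',r')$ if $B(x,r)\subset B(x',r')$ and $r'\lesssim r$.
* Each coefficient is $O(\operatorname{diam}E/r)$, so scales $r\gtrsim\operatorname{diam}E$ are harmless in Carleson estimates.
* By Fubini, if $h$ is Carleson and $A\ge1$ is fixed, then
$$(x,r)\mapsto r^{-k}\int_{B(x,Ar)}h(y,\lambda r)\,d\mu(y)\quad\text{is Carleson, uniformly in }0<\lambda\le A. \tag{2.3}$$

## 3. Sufficiency: (3)⇒(4)

For a polynomial $P$ on $\mathbb R^k$, let $\|P\|$ be the largest modulus of its coefficients. Call $X\subset\mathbb H^n$ *$\Lambda$-norming* if
$$\|P\|\le\Lambda\sup_{p\in X}|P(a(p))|\qquad\text{whenever }\deg P\le2.$$

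**Lemma 3.1.** *Let $X\subset B(0,M)$ be $\Lambda$-norming, and let $V$ be a horizontal $k$-plane. Suppose every point of $X$ is within $\varepsilon$ of both $V_*$ and $V$, where $\varepsilon\le\varepsilon_0(n,M,\Lambda)$. Then $V=\{v(s):s\in\mathbb R^k\}$ with $v$ affine and $a(v(s))=s$, and the other coordinates of $v$ satisfy*
$$\|w\|\lesssim\varepsilon,\qquad\|b\|+\|\zeta\|\lesssim\varepsilon^2 .$$
*Consequently, for $y\in B(0,M)$,*
$$d(y,V_*)\le d(y,V)+C\varepsilon, \tag{3.1}$$
$$\operatorname{dist}(\pi y,\pi V_*)\le\operatorname{dist}(\pi y,\pi V)+C\varepsilon^2\qquad\text{if }k=n. \tag{3.2}$$

*Proof.* Move each point of $X$ by at most $\varepsilon$ to a point of $V$. The $a$-coordinates move by at most $\varepsilon$, so the resulting set $X'\subset V$ is $2\Lambda$-norming if $\varepsilon_0$ is small. In particular, $a(X')$ lies in no hyperplane.

The set $V$ is a $k$-dimensional affine subspace of $\mathbb C^n\times\mathbb R$. Therefore $a:V\to\mathbb R^k$ is an affine bijection. Let $v$ be its inverse. Along $v$, the coordinates $b,w$ are affine and $\zeta$ has degree at most two.

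Points of $X'$ are within $2\varepsilon$ of $V_*$. By (2.1), $|w|\lesssim\varepsilon$ and $|\zeta|\lesssim\varepsilon^2$ on $X'$. Hence $\|w\|\lesssim\varepsilon$ and $\|\zeta\|\lesssim\varepsilon^2$. Since $V$ is horizontal, (2.2) applies to $v$ and gives
$$b_j=-\partial_j\zeta+\tfrac12\omega(w,\partial_jw).$$
Thus $\|b\|\lesssim\varepsilon^2$.

The point of $V$ nearest to $y$, and the point of $\pi V$ nearest to $\pi y$, correspond to bounded values of $s$. So (3.1) follows from (2.1). Inequality (3.2) follows because there is no $w$-coordinate when $k=n$. ∎

**Lemma 3.2.** *Let $E$ be $k$-regular and let $M,c>0$. There are $\varepsilon_0,\Lambda>0$, depending only on $n,M,c$ and the regularity constant, with the following property. If $X\subset E\cap B(0,M)$ has $\mu(X)\ge c$ and lies within $\varepsilon_0$ of $V_*$, then $X$ is $\Lambda$-norming.*

*Proof.* Write $\rho=\varepsilon_0<1$. Take a maximal $\rho$-separated subset of $a(X)$, with $N$ points. By (2.1), $X$ is covered by $N$ sets of diameter $O(\rho)$, so $N\rho^k\gtrsim c$. The $\rho$-neighbourhood of $a(X)$ therefore has Lebesgue measure at least some $c_1>0$ independent of $\rho$.

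Nonzero polynomials have null zero sets. By compactness, there is $\kappa=\kappa(k,M,c_1)>0$ such that
$$|\{s\in B^k(0,M+1):|P(s)|\le\kappa\}|<c_1$$
whenever $\deg P\le2$ and $\|P\|=1$. For such $P$ we get $\sup_{a(X)}|P|\ge\kappa-C\rho$. This is at least $\kappa/2$ if $\rho$ is small. ∎

Put $\alpha=\beta^2+\beta_{\mathbb C}$. For each ball $B=B(x,r)$ with $x\in E$ and $r\le\operatorname{diam}E$, choose minimizers $V_B$ for $\beta(x,r)$ and $W_B$ for $\beta_{\mathbb C}(x,r)$. They exist by compactness. Let $U_B$ be a real affine $k$-plane containing the orthogonal projection of $\pi V_B$ onto $W_B$. Lower regularity gives
$$d(x,V_B)+\operatorname{dist}(\pi x,W_B)+\operatorname{dist}(\pi x,U_B)\lesssim r. \tag{3.3}$$

**Lemma 3.3.** *If $y\in E$ and $B'=B(y,r/2)\subset B=B(x,r)$, then*
$$d(y,V_B)\le d(y,V_{B'})+Cr\beta(x,r),$$
$$\operatorname{dist}(\pi y,U_B)\le\operatorname{dist}(\pi y,U_{B'})+Cr\alpha(x,r).$$

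*Proof.* Put $\varepsilon=\beta(x,r)$ and $\eta=\beta_{\mathbb C}(x,r)\le\varepsilon$. By (3.3) we may assume that $\varepsilon$ is smaller than any fixed constant. Normalize so that $r=1$, $V_B=V_*$ and $B\subset B(0,M)$ with $M\lesssim1$.

By Chebyshev's inequality there is $X\subset E\cap B'$ with $\mu(X)\gtrsim1$ such that, for $p\in X$,
$$d(p,V_*)+d(p,V_{B'})\lesssim\varepsilon,\qquad\operatorname{dist}(\pi p,W_B)+\operatorname{dist}(\pi p,W_{B'})\lesssim\eta .$$
By Lemma 3.2, $X$ is norming. Lemma 3.1 then gives the first inequality, together with a parametrization $v(s)$ of $V_{B'}$.

Let $\Pi,\Pi'$ be the orthogonal projections onto $W_B,W_{B'}$, and let $T,T'$ be their linear parts. Let $T_*$ be the orthogonal projection onto $\mathbb C^k\times\{0\}$.

The affine map $s\mapsto\Pi(s,0)-(s,0)$ is $O(\varepsilon)$ on $a(X)$, so its coefficients are $O(\varepsilon)$. Since $T$ is complex linear, $\|(T-I)T_*\|\lesssim\varepsilon$. The orthogonal projections $T$ and $T_*$ have equal rank, so $\|T-T_*\|=\|(T-I)T_*\|$. The same reasoning applies to $T'$. Thus
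$$\|T-T_*\|+\|T'-T_*\|\lesssim\varepsilon. \tag{3.4}$$

For $p\in X$ we have $|(\Pi'-\Pi)(\pi p)|\lesssim\eta$ and $|\pi p-(a(p),0)|\lesssim\varepsilon$. By (3.4), $|(\Pi'-\Pi)(a(p),0)|\lesssim\eta+\varepsilon^2$. Hence the coefficients of $s\mapsto(\Pi'-\Pi)(s,0)$ are $O(\eta+\varepsilon^2)$. Now
$$\Pi'(\pi v(s))-\Pi(s,0)=(\Pi'-\Pi)(s,0)+T'(ib(s),0)+(T'-T_*)(0,w(s)).$$
By Lemma 3.1 and (3.4), this affine map has coefficients $O(\eta+\varepsilon^2)$.

In particular, the coefficients of $s\mapsto\Pi'(\pi v(s))$ are within $O(\varepsilon)$ of those of $s\mapsto(s,0)$. This map therefore parametrizes $U_{B'}$, and the point of $U_{B'}$ nearest to $\pi y$ has a bounded parameter $s$. That point is within $O(\eta+\varepsilon^2)$ of $\Pi(s,0)\in U_B$. ∎

**Proposition 3.4.**

* *(a) If $m\ge1$ and $\alpha^m$ is Carleson, then $\beta_\pi^m$ is Carleson.*
* *(b) If $\beta^4$ is Carleson, then the WGL holds, and $\beta_q^4$ is Carleson whenever $1/q>1/4-1/k$.*

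*Proof.* Let $B=B(x,2r)$ with $2r\le\operatorname{diam}E$, and let $y\in E\cap B(x,r)$. Apply Lemma 3.3 along the chain $B\supset B(y,r)\supset B(y,r/2)\supset\cdots$. The remainders tend to zero by (3.3). Using quasi-monotonicity for the first term, we obtain
$$\frac{d(y,V_B)}r\lesssim\sum_{j\ge-2}2^{-j}\beta(y,2^{-j}r),\qquad \frac{\operatorname{dist}(\pi y,U_B)}r\lesssim\sum_{j\ge-2}2^{-j}\alpha(y,2^{-j}r). \tag{3.5}$$

(a) By (3.5) and Jensen's inequality,
$$\beta_\pi(x,r)^m\lesssim\sum_{j\ge-2}2^{-j}r^{-k}\int_{B(x,r)}\alpha(y,2^{-j}r)^m\,d\mu(y).$$
Now apply (2.3).

(b) For any $V$, some $y\in E\cap B(x,r)$ has $d(y,V)\ge r\beta_\infty(x,r)$. Integrating over $B(y,r\beta_\infty(x,r)/2)$ gives the standard bound $\beta_\infty(x,r)^{k+1}\lesssim\beta(x,2r)$. The WGL follows by Chebyshev's inequality.

For the last claim we may assume $q\ge4$. Put
$$A_j=r^{-k}\int_{B(x,5r)}\beta(y,2^{1-j}r)^4\,d\mu(y).$$
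By quasi-monotonicity and regularity, the function $g_j=\beta(\cdot,2^{-j}r)$ satisfies $\|g_j\|_4^4\lesssim A_j$ and $\|g_j\|_\infty^4\lesssim2^{jk}A_j$ on $B(x,r)$. Hence $\|g_j\|_q\lesssim2^{jk(1/4-1/q)}A_j^{1/4}$.

Put $\kappa=1-k(1/4-1/q)>0$. Then (3.5) and Jensen's inequality give $\beta_q(x,r)^4\lesssim\sum_{j\ge-2}2^{-j\kappa}A_j$. Apply (2.3). ∎

Part (a) with $m=2$, together with part (b), proves (3)⇒(4). Part (b) also gives the assertion about $\beta_q$ in Theorem A.

## 4. Necessity: (1)⇒(2)

Put
$$\varphi_{V,r}(p)=\frac{\operatorname{dist}(\pi p,\pi V)}r+\frac{d(p,V)^2}{r^2},\qquad \sigma(x,r)=\inf_Vr^{-k}\int_{B(x,r)}\varphi_{V,r}\,d\mu .$$
The coefficient $\sigma$ is bounded and quasi-monotone, and $\hat\beta^4\lesssim\sigma^2$ by Cauchy–Schwarz. We show that BPBI makes $\sigma^2$ Carleson.

The Poincaré inequality is used in Step 4 below as in [CFZ], where it is applied to intrinsic graphs with $k=n$. The passage from big pieces to the whole set follows the scheme of [DS2, Part IV].

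**Lemma 4.1.** *Let $f=(F,t):\mathbb R^k\to\mathbb H^n$ be $L$-Lipschitz, and $L$-bi-Lipschitz on a compact set $K$. Suppose $D=B^k(u_0,\rho)$ satisfies $|K\cap D|\ge c\rho^k$. Then some horizontal $k$-plane $V$ satisfies*
$$\rho^{-k}\int_D(\varphi_{V,\rho}\circ f)^2\lesssim_{L,c}\Omega(u_0,\rho)^2,$$
*where $\Omega$ is the Dorronsoro coefficient of $F$.*

*Proof.* Rescale so that $D$ is the unit ball, and write $\Omega=\Omega(0,1)$. Let $A$ be the minimizing affine map. Its linear part is $O(1)$. We may assume that $\Omega$ is small, since otherwise any horizontal plane through $f(0)$ works. Since $F-A$ is Lipschitz,
$$\sup_D|F-A|\lesssim\Omega^{2/(k+2)}.$$

*Step 1: $A$ is nondegenerate.* Let $e$ be a unit vector. By Fubini there are $u,u'\in K\cap D$ such that $u'-u$ is a positive multiple of $e$ and $|u'-u|\gtrsim1$. On the segment $[u,u']$,
$$|F-F(u)|\lesssim\lambda:=|\partial_eA|+\Omega^{2/(k+2)}.$$
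By (2.2), the last coordinate of $f(u)^{-1}f(u')$ equals $\frac12\int_{[u,u']}\omega(F-F(u),\partial_eF)$, which is $O(\lambda)$. Hence $1\lesssim d(f(u),f(u'))\lesssim\lambda+\lambda^{1/2}$. For small $\Omega$ this gives $|\partial_eA|\gtrsim1$, uniformly in $e$.

*Step 2: $\omega$ almost vanishes on the directions of $A$.* Fix $\psi\in C_c^\infty(D)$ with $\int\psi=1$, and fix indices $j,l$. For Lipschitz maps $G,H:D\to\mathbb C^n$, put
$$S(G,H)=\int\big(\partial_l\psi\;\omega(G,\partial_jH)-\partial_j\psi\;\omega(G,\partial_lH)\big).$$
Every Lipschitz function $h$ satisfies $\int(\partial_l\psi\,\partial_jh-\partial_j\psi\,\partial_lh)=0$. Taking $h=\omega(G,H)$ shows that $S$ is symmetric. Taking $h=t$ and using (2.2) shows that $S(F,F)=0$. Integration by parts now gives
$$2\omega(\partial_jA,\partial_lA)=S(A,A)=S(A-F,A+F)=O(\Omega).$$

*Step 3: correcting the directions.* Define $v_1,\dots,v_k$ inductively. Let $v_j$ be $\partial_jA$ minus its orthogonal projection onto the real span of $iv_1,\dots,iv_{j-1}$. Since $\omega(v,v')$ is the real inner product of $iv$ and $v'$, we have $\omega(v_l,v_j)=0$ for all $l,j$.

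Suppose $|v_l-\partial_lA|\lesssim\Omega$ for all $l<j$. By Step 1, these $v_l$ are uniformly linearly independent. By Step 2, $|\omega(v_l,\partial_jA)|\lesssim\Omega$. Hence $|v_j-\partial_jA|\lesssim\Omega$ as well.

So $V_0=\operatorname{span}_{\mathbb R}\{v_1,\dots,v_k\}$ is $k$-dimensional, $\omega$ vanishes on it, and
$$\|\operatorname{dist}(F,A(0)+V_0)\|_{L^2(D)}\lesssim\Omega.$$

*Step 4: the vertical coordinate.* After an isometry, $A(0)+V_0=\pi V_*$. The coordinates $b,w$ of $f$ are then bounded on $D$ and are $O(\Omega)$ in $L^2(D)$. By (2.2), $|\nabla\zeta|\lesssim|b|+|w|$.

A vertical translation makes $\int_D\zeta=0$, and the Poincaré inequality then gives $\|\zeta\|_{L^2(D)}\lesssim\Omega$. Finally, (2.1) gives $\varphi_{V_*,1}\circ f\lesssim|b|+|w|+|\zeta|$ on $D$. ∎

**Lemma 4.2.** *Suppose $E$ has BPBI, $x_0\in E$ and $0<R<\operatorname{diam}E$. Then $\int_0^R\sigma(x,r)^2\,dr/r\lesssim1$ for all $x$ in a subset of $E\cap B(x_0,R)$ of measure $\gtrsim R^k$.*

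*Proof.* By BPBI there are a compact set $K\subset B^k(0,R)$ with $|K|\gtrsim R^k$ and a bi-Lipschitz map $f$ of $K$ onto a set $G\subset E\cap B(x_0,R)$. Extend $f$ to $\mathbb R^k$ by [WY]. Let $L$ bound both the bi-Lipschitz constant on $K$ and the Lipschitz constant of the extension. Put $C_1=3L+1$ and
$$K'=\{u\in K:|K\cap B^k(u,\rho)|\ge c'\rho^k\text{ for all }0<\rho\le C_1R\}.$$
The $5r$-covering lemma gives $|K\setminus K'|\lesssim c'R^k$. Fix $c'$ so small that $|K'|\ge|K|/2$.

Let $\delta(y)=d(y,G)$. We claim that for $u_0\in K'$, $x=f(u_0)$ and $r\le R$,
$$\sigma(x,r)^2\lesssim\Omega(u_0,C_1r)^2+r^{-k}\int_{B(x,r)}\frac{\delta(y)^2}{r^2}\,d\mu(y). \tag{4.1}$$

Let $V$ be given by Lemma 4.1 for $D=B^k(u_0,C_1r)$, and put $\varphi=\varphi_{V,r}$. For $y\in Y:=(E\cap B(x,r))\setminus G$, choose $u(y)\in K$ measurably with $d(y,f(u(y)))\le2\delta(y)$. Put $D_y=B^k(u(y),\delta(y))$. Since $\delta(y)\le r$, we have $D_y\subset D$. For $u\in D_y$ we have $d(y,f(u))\lesssim\delta(y)$, and so
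$$\varphi(y)\lesssim\varphi(f(u))+\delta(y)/r.$$
Average this over $D_y$ and integrate over $Y$. On $G\cap B(x,r)$, change variables by $f$. Together these give
$$\int_{B(x,r)}\varphi\,d\mu\lesssim\int_D(1+N)\,\varphi\circ f+\int_{B(x,r)}\frac\delta r\,d\mu,\qquad N(u)=\int_Y\frac{\mathbf 1_{D_y}(u)}{\delta(y)^k}\,d\mu(y).$$

If $D_y$ meets $D_{y'}$ and $\delta(y')\le\delta(y)$, then $d(y,y')\lesssim\delta(y)$ and $|D_y\cap D_{y'}|\lesssim\delta(y')^k$. By symmetry,
$$\int N^2\lesssim\int_Y\delta(y)^{-k}\mu\big(B(y,C\delta(y))\big)\,d\mu(y)\lesssim r^k .$$
Now (4.1) follows from Cauchy–Schwarz and Lemma 4.1.

Integrate (4.1) against $d\mu(x)\,dr/r$ over $f(K')\times(0,R)$. By Dorronsoro's theorem, the first term contributes $O(R^k)$. In the second term, $x\in G$ and $y\in B(x,r)$ force $r\ge\delta(y)$. Its contribution is therefore at most
$$C\int_{B(x_0,2R)\setminus G}\int_{\delta(y)}^\infty\frac{\delta(y)^2}{r^3}\,dr\,d\mu(y)\lesssim R^k.$$
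Since $\mu(f(K'))\gtrsim R^k$, Chebyshev's inequality finishes the proof. ∎

*Proof of (1)⇒(2).* We use the usual John–Nirenberg argument. Take Christ's dyadic cubes on $E$. Up to null sets, they form nested partitions into cubes $Q$ of size $l_Q=\lambda^j\lesssim\operatorname{diam}E$, where $\lambda>1$ is fixed. Each $Q$ has diameter $O(l_Q)$ and contains a ball of $E$ of radius $\gtrsim l_Q$. Cubes of different generations are regarded as distinct. Put
$$s_Q=\sup\{\sigma(x,r)^2:x\in Q,\ l_Q\le r\le\lambda l_Q\}.$$
By quasi-monotonicity, $s_Q\lesssim\int_{Cl_Q}^{2Cl_Q}\sigma(x,r)^2\,dr/r$ for every $x\in Q$.

By Lemma 4.2 and the boundedness of $\sigma$, there are $N_0,\eta>0$ such that each cube $Q_0$ has a subset of measure at least $\eta\mu(Q_0)$ on which $\sum_{x\in Q\subset Q_0}s_Q\le N_0$.

Consider the maximal cubes $Q\subset Q_0$ with $\sum_{Q\subset Q'\subset Q_0}s_{Q'}>N_0$. They miss this subset, so their total measure is at most $(1-\eta)\mu(Q_0)$. The subcubes of $Q_0$ contained in none of them contribute at most $N_0\mu(Q_0)$ to $\sum s_Q\mu(Q)$. Iterating inside the maximal cubes gives
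$$\sum_{Q\subset Q_0}s_Q\mu(Q)\le N_0\eta^{-1}\mu(Q_0).$$
Thus $\sigma^2$ is Carleson, and Theorem A is proved. ∎

## 5. Proof of Theorem C

Write $I(E)$ for the integral in Theorem C and $\Delta=\operatorname{diam}E$. The bound $\Delta+I(E)\lesssim\ell(E)$ is due to Li and Schul [LS1]. It is also contained in Li's theorem, since $\beta^E_\infty\le\hat\beta^E_\infty$.

For the converse, first let $E$ be finite with $\Delta>0$, so that $\ell(E)<\infty$. We apply Lemma 3.1 in balls containing three well-separated points of $E$. The remaining balls will cost only a small multiple of $\ell(E)$.

**Discretization.** For each integer $j$ with $8\cdot2^{-j}\le\Delta/2$, choose a maximal $2^{-j}$-separated subset of $E$. Let $\mathcal B_j$ consist of the balls of radius $8\cdot2^{-j}$ centred at its points, and let $\mathcal B=\bigcup_j\mathcal B_j$. Each $\mathcal B_j$ has bounded overlap.

For $B=B(x_B,r_B)\in\mathcal B$, let $\beta_B=\beta^E_\infty(x_B,r_B)$, and let $V_B$ be a minimizing line. Put
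$$h_B=r_B^{-1}\sup\{\operatorname{dist}(\pi y,\pi V_B):y\in E\cap\tfrac38B\}.$$

Suppose $B(p,r)$ meets $E$ and $2^{-j-1}<r\le2^{-j}$ for one of our indices $j$. Then $B(p,r)\subset\frac38B$ for some $B\in\mathcal B_j$, so $\hat\beta^E_\infty(p,r)^4\lesssim h_B^2+\beta_B^4$. At the remaining scales $r\gtrsim\Delta$ we have $\hat\beta^E_\infty(p,r)^4\lesssim(\Delta/r)^2$, and these scales contribute $O(\Delta)$ to Li's integral. Li's theorem therefore gives
$$\ell(E)\lesssim\Delta+\sum_{B\in\mathcal B}(h_B^2+\beta_B^4)r_B. \tag{5.1}$$

For $B\in\mathcal B_j$ we have $\beta_B\lesssim\beta_\infty^E(p,r)$ whenever $d(p,x_B)<2^{-j-1}$ and $9\cdot2^{-j}<r\le18\cdot2^{-j}$. These regions of pairs $(p,r)$ are disjoint, so
$$\sum_B\beta_B^4r_B\lesssim I(E). \tag{5.2}$$

**Thin balls.** Call $B\in\mathcal B$ *thin* if $E\cap B$ contains no three points with mutual distances at least $r_B/100$. We claim that
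$$\sum_{B\text{ thin}}r_B\lesssim\ell(E). \tag{5.3}$$

Let $\Gamma\supset E$ be a curve and let $B=B(x,r)$ be thin. The values of $d(x,\cdot)$ on $E\cap B$ lie in the union of $[0,r/100]$ and one interval of length $r/50$. Hence one of the numbers $r/4$ and $3r/4$ differs by at least $r/5$ from every value of $d(x,\cdot)$ on $E$.

Since $\Gamma$ is connected and $r\le\Delta/2$, this number equals $d(x,q)$ for some $q\in\Gamma$. The set $\Gamma_B=\Gamma\cap B(q,r/10)$ lies in $B$ and has $\mathcal H^1(\Gamma_B)\ge r/10$. Its points satisfy $r/10\le d(\cdot,E)\le r$. The sets $\Gamma_B$ therefore have bounded overlap, which proves (5.3).

**Balls that are not thin.** Suppose $B'\subset B$ belong to $\mathcal B$, $r_{B'}=r_B/2$, and $B'$ is not thin. Then for $y\in E\cap B'$,
$$\operatorname{dist}(\pi y,\pi V_B)\le\operatorname{dist}(\pi y,\pi V_{B'})+Cr_B\beta_B^2. \tag{5.4}$$

This is trivial unless $\beta_B$ is small. In that case normalize so that $r_B=1$, $V_B=V_*$ and $B\subset B(0,2)$. The set $E\cap B'$ lies within $\beta_B$ of both $V_B$ and $V_{B'}$. By (2.1), it contains three points whose $a$-coordinates are $1/400$-separated. It is norming by Lagrange interpolation, so (3.2) gives (5.4).

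**Absorption.** Fix $\tau\in(0,1)$ and put
$$e_B=\tau^{-1}\beta_B^2+\tau\mathbf 1_{\{B\text{ thin}\}}.$$
Let $B_0\in\mathcal B_j$ and $y\in E\cap\frac38B_0$. For $m\ge1$, choose $B_m\in\mathcal B_{j+m}$ with centre within $2^{-j-m}$ of $y$. Then $B_0\supset B_1\supset\cdots$. Since $E$ is finite, there is a least $m\ge0$ such that $B_{m+1}$ is thin. At this index,
$$\operatorname{dist}(\pi y,\pi V_{B_m})\le r_{B_m}\beta_{B_m}\le r_{B_m}(\tau^{-1}\beta_{B_m}^2+\tau)\le r_{B_m}e_{B_m}+2r_{B_{m+1}}e_{B_{m+1}}.$$
At all earlier indices (5.4) applies. Hence $\operatorname{dist}(\pi y,\pi V_{B_0})\lesssim\sum_{l\ge0}r_{B_l}e_{B_l}$.

By Cauchy–Schwarz, $(\sum_l2^{-l}e_{B_l})^2\lesssim\sum_l2^{-3l/2}e_{B_l}^2$. Taking the supremum over $y$, we obtain for every $B\in\mathcal B$
$$h_B^2\lesssim\sum_{B'\in\mathcal B,\ B'\subset B}(r_{B'}/r_B)^{3/2}e_{B'}^2 .$$
Each $B'$ lies in boundedly many balls of each generation. So (5.2) and (5.3) give
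$$\sum_Bh_B^2r_B\lesssim\sum_{B'}e_{B'}^2r_{B'}\sum_{B\supset B'}\Big(\frac{r_{B'}}{r_B}\Big)^{1/2}\lesssim\sum_{B'}e_{B'}^2r_{B'}\lesssim\tau^{-2}I(E)+\tau^2\ell(E).$$
By (5.1),
$$\ell(E)\le C\big(\Delta+\tau^{-2}I(E)+\tau^2\ell(E)\big)$$
with $C$ absolute. Choosing $\tau$ with $C\tau^2\le1/2$ proves the theorem for finite sets.

Now let $E$ be arbitrary with $\Delta+I(E)<\infty$. Take increasing finite sets $E_m\subset E$ with dense union. Since $I(E_m)\le I(E)$, each $E_m$ lies on a curve of measure $O(\Delta+I(E))$. These curves have parametrizations on $[0,1]$ with Lipschitz constants $O(\Delta+I(E))$. By Arzelà–Ascoli, a subsequence converges to a curve with the same bound. The limit is compact and contains every $E_m$, so it contains $E$. ∎

## 6. Proof of Theorem B

The positive statements follow from Theorem A and (1.1). For the counterexamples we use Juillet's zigzag construction [J]. Small angles that are not square summable were used for a similar purpose in [DS1, §20].

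### The curves

Let $\theta_0\ge\theta_1\ge\dots>0$, with $\theta_0$ small. Let $g_0:[0,1]\to\mathbb H^1$ be a horizontal unit segment. Given a horizontal polygon $g_j$ with $4^j$ edges of length $l_j$, replace each edge by four horizontal edges of length
$$l_{j+1}=l_j/(4\cos\theta_j),$$
making angles $\theta_j,-\theta_j,-\theta_j,\theta_j$ with the old edge. The planar zigzag encloses zero signed area with the old edge, so by (2.2) the endpoints are preserved. Parametrize the resulting polygon $g_{j+1}$ on $[0,1]$ at constant speed.

In coordinates adapted to the old edge, $g_j(s)$ and $g_{j+1}(s)$ have the same $a$-coordinate. Along $g_{j+1}$ we have $|b|\lesssim\theta_jl_j$, and $|\zeta|\lesssim\theta_jl_j^2$ by (2.2). Hence $g_j$ converges to a curve $g$, and
$$d(g(s),g_j(s))\lesssim\theta_j^{1/2}l_j,\qquad|\pi g(s)-\pi g_j(s)|\lesssim\theta_jl_j. \tag{6.1}$$

A vertex first appearing in $g_h$ has turning angle at most $2\theta_{h-1}$. This angle never changes, because both adjacent edges are rotated by the same amount at each later step.

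If $4^{-j}\le|s-s'|\le4^{1-j}$, the part of $g_j$ between $s$ and $s'$ meets at most five edges, and these are almost parallel. For small $\theta_0$, (6.1) therefore gives
$$d(g(s),g(s'))\approx|\pi g(s)-\pi g(s')|\approx l_j. \tag{6.2}$$

Let $\Gamma=g([0,1])$. For a $1$-regular set $Y\subset\Gamma$, put
$$Y^\sharp=\{((z,u,0),t):(z,t)\in Y,\ u\in[0,1]^{k-1}\}\subset\mathbb H^n.$$
If $k<n$, also put
$$Y^\flat=\{((\operatorname{Re}z,\operatorname{Im}z,u,0),0):(z,t)\in Y,\ u\in[0,1]^{k-1}\}\subset\mathbb H^n.$$
By (6.2), both sets are bi-Lipschitz equivalent to $Y\times[0,1]^{k-1}$, so both are $k$-regular. On $Y^\sharp$ we have $\beta_{\mathbb C}\equiv0$.

**Lemma 6.1.** *If $\sum_j\theta_j^m<\infty$, then $\beta_\infty^{2m}$ is Carleson on $Y^\sharp$, and $\beta_\infty^m$ is Carleson on $Y^\flat$.*

*Proof.* For $y=g(s)$, let $\phi_j(y)$ be the maximum of $\theta_j$ and the turning angles of $g_j$ at parameters within $4^{-j}$ of $s$. Let $cl_{j+1}<r\le cl_j$, with $c$ a small constant. By (6.2), the ball of radius $r$ about a point over $y$ involves only such parameters.

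Compare with the line through an edge of $g_j$ at $s$, multiplied by $\mathbb R^{k-1}$. This is a horizontal $k$-plane in both models. By (2.1), (2.2) and (6.1), at this point and scale,
$$\beta_\infty\lesssim\phi_j(y)^{1/2}\ \text{ on }Y^\sharp,\qquad\beta_\infty\lesssim\phi_j(y)\ \text{ on }Y^\flat .$$
It remains to show that, for $y_0\in Y$ and $R\approx l_{j_0}$,
$$\sum_{j\ge j_0}\int_{Y\cap B(y_0,R)}\phi_j^m\,d\mathcal H^1\lesssim R.$$

The terms $\theta_j^m$ contribute $O(R)$. A vertex $v$ first appearing in $g_h$ affects $\phi_j$ only for $j\ge h$, and only on $B(v,Cl_j)$. Put $h'=\max(h,j_0)$. The total contribution of $v$ is $O(\theta_{h-1}^ml_{h'})$, and it is zero unless $v$ is within $Cl_{h'}$ of $Y\cap B(y_0,R)$.

The vertices of $g_{h'}$ are $\gtrsim l_{h'}$-separated and $Y$ is $1$-regular. So for each $h'$ there are $O(R/l_{h'})$ contributing vertices. Summing over $h'\ge j_0$ gives $O(R(1+\sum_j\theta_j^m))$. ∎

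### Failure of sufficiency

Take $\theta_j=\theta_0(j+1)^{-1/2}$. Then $4^jl_j=\prod_{h<j}(\cos\theta_h)^{-1}$ increases to infinity. Put $m_j=\lfloor\log_4(4^jl_j)\rfloor$ and $J=\{j\ge1:m_j>m_{j-1}\}$. The set $J$ is infinite, and $\#(J\cap[1,j])=m_j$. Define
$$K=\Big\{\sum_{j\ge1}s_j4^{-j}:s_j\in\{0,1,2,3\},\ s_j=1\text{ for }j\in J\Big\},\qquad Y=g(K).$$
The natural probability measure on $K$ gives each cylinder of generation $j$ the mass $4^{m_j-j}\approx l_j$. By (6.2), $Y$ is $1$-regular. For $j\in J$, the cylinders of generation $j$ are at least $3\cdot4^{-j}$ apart. Their images split $Y$ into pieces of diameter $O(l_j)$ and mutual distances $\gtrsim l_j$.

We claim that there is no bi-Lipschitz map $f:A\to Y\times[0,1]^{k-1}$ with $A\subset\mathbb R^k$ of positive measure. Suppose there is one. We may take $A$ closed. Let $u_0\in A$ be a density point, and fix $M>1$ and a small $\eta>0$.

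For large $j\in J$, every point of $A_j=A\cap B^k(u_0,Ml_j)$ can be joined to $u_0$ by a chain in $A$ with steps at most $\eta l_j$. If $\eta$ is small, $f(A_j)$ must lie over a single piece of $Y$. Therefore
$$(Ml_j)^k\lesssim\mathcal H^k(f(A_j))\lesssim l_j(Ml_j)^{k-1},$$
with constants independent of $M$. This is false for large $M$.

Thus neither $Y^\sharp$ nor $Y^\flat$ has BPBI. By Lemma 6.1, on $Y^\sharp$ the function $\beta^p$ is Carleson for every $p>4$, while $\beta_{\mathbb C}\equiv0$. On $Y^\flat$, both $\beta^p$ and $\beta_{\mathbb C}^p$ are Carleson for every $p>2$. This proves (a) and (c).

### Failure of necessity

Take $\theta_j=c\,(j+2)^{-1/2}/\log(j+2)$ with $c$ small. Then $\sum\theta_j^2<\infty$, so $l_j\approx4^{-j}$. By (6.2), $\Gamma^\sharp$ is a bi-Lipschitz image of $[0,1]^k$, and hence has BPBI.

Write $\gamma=\pi g$, $l=l_{j+1}$ and $\rho=4^{-j-1}$. Let $s$ lie in the first quarter of a $4$-adic interval of length $4^{-j}$. The arcs of $\gamma$ over the first and fourth quarters are translates of each other, as are those over the second and third. Up to a common rotation,
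$$\gamma(s+3\rho)-\gamma(s)=l(e^{i\theta_j}+2e^{-i\theta_j}),\qquad\gamma(s+2\rho)-\gamma(s+\rho)=le^{-i\theta_j}.$$
Let $e_1,\dots,e_{k-1}$ be the coordinate vectors in the $u$-variables. The two vectors above and $le_1,\dots,le_{k-1}$ have length $O(l)$ and span a parallelepiped of volume $l^{k+1}\sin2\theta_j$. So, for any real $k$-dimensional subspace, one of them is at distance $\gtrsim\theta_jl$ from it.

Consequently, for any real affine $k$-plane $U$, one of the points
$$(\gamma(s+\nu\rho),u,0)\quad(0\le\nu\le3),\qquad(\gamma(s),u+le_\nu,0)\quad(1\le\nu\le k-1)$$
is at distance $\gtrsim\theta_jl$ from $U$. Integrate over $s$ in the first quarter, and over $u$ in a cube of side $l$ chosen so that all these points lie in $\pi(\Gamma^\sharp)$. This gives
$$\beta_\pi(x,r)\gtrsim\theta_j\qquad(x\in\Gamma^\sharp,\ Cl_j\le r\le2Cl_j).$$

For $1\le m<2$ we have $\sum\theta_j^m=\infty$, so $\beta_\pi^m$ is not Carleson. Since $\beta_{\mathbb C}\equiv0$, Proposition 3.4(a) shows that $\beta^{2m}$ is not Carleson. As $\beta$ is bounded, $\beta^p$ is not Carleson for any $p<4$. This proves (b). ∎

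## References

[CFZ] Y. Chen, K. Fässler, K. Zambanini, *On low-dimensional uniform rectifiability in Heisenberg groups – Part 2*, arXiv:2608.30269.

[C] M. Christ, *A T(b) theorem with remarks on analytic capacity and the Cauchy integral*, Colloq. Math. 60/61 (1990).

[DS1] G. David, S. Semmes, *Singular integrals and rectifiable sets in $\mathbb R^n$*, Astérisque 193 (1991).

[DS2] G. David, S. Semmes, *Analysis of and on uniformly rectifiable sets*, Math. Surveys Monogr. 38, AMS, 1993.

[D] J. R. Dorronsoro, *A characterization of potential spaces*, Proc. Amer. Math. Soc. 95 (1985).

[FPZ] K. Fässler, A. Pinamonti, K. Zambanini, *On low-dimensional uniform rectifiability in Heisenberg groups*, arXiv:2601.03837.

[FFP] F. Ferrari, B. Franchi, H. Pajot, *The geometric traveling salesman problem in the Heisenberg group*, Rev. Mat. Iberoam. 23 (2007).

[H] I. Hahlomaa, *A sufficient condition for having big pieces of bilipschitz images of subsets of Euclidean space in Heisenberg groups*, arXiv:1212.0687.

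[J] N. Juillet, *A counterexample for the geometric traveling salesman problem in the Heisenberg group*, Rev. Mat. Iberoam. 26 (2010).

[Li] S. Li, *Stratified β-numbers and traveling salesman in Carnot groups*, J. Lond. Math. Soc. 106 (2022); arXiv:1902.03268.

[LS1] S. Li, R. Schul, *The traveling salesman problem in the Heisenberg group: upper bounding curvature*, Trans. Amer. Math. Soc. 368 (2016).

[LS2] S. Li, R. Schul, *An upper bound for the length of a traveling salesman path in the Heisenberg group*, Rev. Mat. Iberoam. 32 (2016).

[S] R. Schul, *Bi-Lipschitz decomposition of Lipschitz functions into a metric space*, Rev. Mat. Iberoam. 25 (2009).

[WY] S. Wenger, R. Young, *Lipschitz extensions into jet space Carnot groups*, Math. Res. Lett. 17 (2010).
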